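\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{Endpoint Riesz inequalities for nonlinear Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Riesz inequality $\norm{Df}_r\le C\norm{\Delta^{1/2}f}_r$ for
$1<r\le2$, its weak type $(1,1)$ endpoint with constant $2$, and the reverse
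inequality for $r\ge2$, for Laplacians that need not be linear. The results
apply to the Cheeger Laplacian of an arbitrary metric measure space, to Finsler
manifolds, and to all convex edge energies on a graph. Under nonnegative
curvature we prove both inequalities for $p$-Laplacians in the optimal range,
with constants independent of the dimension and of the norm used to measure the
gradient. The proofs use a nonlinear obstacle decomposition and a Bochner
identity for the Poisson extension.
\end{abstract}

\maketitle

\section{Introduction}

The Riesz inequality compares the $L^r$ norms of a gradient and of the square
root of the associated Laplacian. It holds in both directions, with
dimension-free constants, in Euclidean space \cite{Stein}, in Gauss space
\cite{Meyer}, and under nonnegative Ricci curvature \cite{Bakry}. Coulhon and
Duong \cite{CD99,CD03} conjectured that for $1<r\le2$ the gradient is controlled
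on every complete manifold. Graph versions were studied in \cite{Russ,CCFR,CCH}.

The obstacle method of Ouyang--Spector--Stockdale \cite{OSS} led to a proof of
that conjecture by Chen--Jiang--Li--Li \cite{CJLL}, who also treated local
Hilbertian Dirichlet spaces. Wang \cite{Wang} obtained the endpoint estimates
for the edge and vertex gradients of a normalized graph. Further extensions are
due to Ouhabaz \cite{Ouhabaz} and to Ba\~nuelos--Hormozi--Volberg \cite{BHV},
who relate the decomposition to the work of Br\'ezis--Strauss \cite{BS}.

All these results concern linear operators. The Laplacian of a general metric
measure space is nonlinear \cite{AGS}, as are those of a normed space and a
Finsler manifold \cite{OS09}, and the $p$-Laplacian of a graph. Such operators
have a canonical square root, constructed by Barbu \cite{Barbu} and Br\'ezis
\cite{Brezis72}, and its $L^2$ norm is given by the energy. We are not aware of
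a comparison between this square root and the gradient at any other exponent.
The usual tools are missing: the square root is not additive, there is no
adjoint transform, and Marcinkiewicz interpolation does not apply.

In this paper we show that both parts of the linear theory survive. The
Coulhon--Duong inequality holds on every metric measure space and for every
convex edge energy on a graph, with the endpoint constant of
\cite{CJLL,Wang}. The theorems of Stein, Meyer and Bakry hold for
$p$-Laplacians and for an arbitrary norm on the gradient, with no smoothness or
uniform convexity assumption on that norm. For linear Laplacians these two
statements reduce to the results just cited.

The first proof replaces the splitting of $\Delta^{1/2}f$ by an approximation of
$f$ itself. We change $f$ on a set of prescribed measure and bound the energy
of the new function by the decreasing rearrangement of $\Delta^{1/2}f$. This
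single bound yields the endpoint, the strong estimates and the reverse
inequality. The obstacle idea comes from \cite{BS,OSS}, the monotonicity
argument from B\'enilan--Crandall \cite{BC}, and the support count on graphs from
\cite{Wang}. The second proof applies the linearized operator to the Poisson
extension, as Ohta--Sturm \cite{OS14} do for the heat flow. Its main point is a
weighted identity for the second derivatives that involves no ellipticity
constants.

\section{Setting and main results}

\subsection{Energies and gradients}
Let $(X,m)$ be a $\sigma$-finite measure space. All functions are real-valued.
An \emph{energy} is a convex lower semicontinuous functional
$\cE:L^2(m)\to[0,\infty]$ such that $\cE(0)=0$ and
\begin{equation}\label{eq:markov}
 \cE\bigl(f-\phi(f-h)\bigr)+\cE\bigl(h+\phi(f-h)\bigr)\le\cE(f)+\cE(h)
\end{equation}
for every nondecreasing $1$-Lipschitz $\phi:\mathbb R\to\mathbb R$ with
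$\phi(0)=0$. This is the Markov property of nonlinear Dirichlet forms; see
\cite{BC,CG}. Write $\dom\cE=\{\cE<\infty\}$. The Laplacian of $\cE$ is the
subdifferential $\Delta=\partial(\frac12\cE)$.

Let $0<H<\infty$. An \emph{$H$-local gradient} for $\cE$ assigns to each
$f\in\dom\cE$ a function $|Df|\ge0$ on a measure space $(Y,\mu)$, so that
\begin{equation}\label{eq:local}
 \cE(f)=\int_Y|Df|^2\,d\mu,\qquad
 \mu\{|Df|\ne|Dh|\}\le H\,m\{f\ne h\}.
\end{equation}
We write $\norm{Df}_r$ for the norm of $|Df|$ in $L^r(\mu)$. There are three main
examples.

\emph{Graphs.} Let $(V,E,\mu)$ be a locally finite weighted graph with
$m(x)=\sum_{y\sim x}\mu_{xy}$, and orient each edge once. For $e=(x,y)$ put
$f(e)=f(x)-f(y)$. Given convex functions $\Phi_e:\mathbb R\to[0,\infty)$ with
$\Phi_e(0)=0$, set
\[
 \cE(f)=\sum_{e\in E}\mu_e\,\Phi_e(f(e)).
\]
On each edge the increment of $\phi(f-h)$ is $\theta(f(e)-h(e))$ for some
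$\theta\in[0,1]$, so convexity gives \eqref{eq:markov}. The edge gradient
$|Df|(e)=\Phi_e(f(e))^{1/2}$ is $1$-local, because the edges meeting a set
$\Omega$ have total weight at most $m(\Omega)$. The vertex gradient
\[
 |Df|(x)=\Bigl(\frac1{2m(x)}\sum_{e\ni x}\mu_e\Phi_e(f(e))\Bigr)^{1/2}
\]
is $H_1$-local if $H_1=\sup_xm(B(x,1))/m(x)<\infty$. The choice
$\Phi_e(s)=s^2$ is the setting of \cite{Wang}, and $\Phi_e(s)=|s|^p$ gives a
multiple of the $p$-Laplacian.

\emph{Metric measure spaces.} Let $X$ be a complete separable metric space and
$m$ a Borel measure that is finite on bounded sets. Let $|Df|$ be the minimal
relaxed gradient, so that $\cE$ is twice the Cheeger energy. By
\cite[Theorem 4.5 and Proposition 4.8]{AGS}, $\cE$ is convex and lower
semicontinuous, \eqref{eq:markov} holds, and $|Df|=|Dh|$ almost everywhere on
$\{f=h\}$. Thus $H=1$.

\emph{Manifolds.} Let $M$ be a manifold with a smooth positive measure $m$, let
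$N$ be a continuous family of norms on $T^*M$, and let $1<p<\infty$. Set
\begin{equation}\label{eq:Np}
 \cE(f)=\int_MN(df)^p\,dm,\qquad |Df|=N(df)^{p/2},
\end{equation}
for $f\in L^2\cap W^{1,1}_{\rm loc}$, and $\cE=\infty$ otherwise. The chain rule
gives \eqref{eq:markov}, and again $H=1$. For $p=2$ this is the Finsler
Laplacian.

\subsection{The square root}
The action of a locally absolutely continuous path $U:[0,\infty)\to L^2(m)$ is
\[
 \frac12\int_0^\infty\bigl(\norm{U'(t)}_2^2+\cE(U(t))\bigr)\,dt.
\]
Let $\cQ(f)$ be the infimum of the action over paths with $U(0)=f$. For
$f\in\dom\cE$ there is a unique minimizer $U$, the \emph{Poisson extension} of
$f$. Its Euler equation is $U''\in\Delta U$. Following \cite{Barbu,Brezis72},
define
\[
 \Lambda f=\Delta^{1/2}f=-U'(0^+).
\]
Lemma~\ref{lem:root} shows that this derivative exists and that
$\norm{\Lambda f}_2^2=\cE(f)$. If $\Delta$ is a linear self-adjoint operator,
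then $U(t)=e^{-t\Delta^{1/2}}f$ and $\Lambda$ is the spectral square root.

\subsection{Main estimates}
Norms that appear below are allowed to be infinite.

\begin{theorem}[Arbitrary geometry]\label{thm:endpoint}
Let $\cE$ be an energy with an $H$-local gradient, and let $f\in\dom\cE$. For
every $\lambda>0$,
\begin{equation}\label{eq:weak}
 \mu\{|Df|>\lambda\}\le\frac{2\sqrt H}{\lambda}\norm{\Delta^{1/2}f}_1.
\end{equation}
Moreover,
\begin{align}
 \norm{Df}_r&\le\frac{\sqrt r}{r-1}\,H^{\frac1r-\frac12}\norm{\Delta^{1/2}f}_r
 &&(1<r\le2),\label{eq:strong}\\
 \norm{\Delta^{1/2}f}_r&\le r\,H^{\frac12-\frac1r}\norm{Df}_r
 &&(2\le r<\infty).\label{eq:reverse}
\end{align}
\end{theorem}

Neither range can be enlarged, even for the linear Laplacian of the Vicsek
graph \cite{CCFR}. Below $r=2$ the square root has an exact description, which
does not require a local gradient. For $t>0$ put
\[
 L(t,f)=\inf\bigl\{\cE(h):h\in L^2(m),\ m\{h\ne f\}\le t\bigr\}.
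\]

\begin{theorem}[Lusin formula]\label{thm:lusin}
Let $1<r<2$. For every energy $\cE$ and every $f\in\dom\cE$,
\[
 C_r^{-1}\norm{\Delta^{1/2}f}_r^r
 \le\int_0^\infty\Bigl(\frac{L(t,f)}t\Bigr)^{r/2}dt
 \le C_r\norm{\Delta^{1/2}f}_r^r,
\]
where $C_r$ depends only on $r$. In particular, if $\cE_1\le\cE_2$ are energies,
then $\norm{\Delta_1^{1/2}f}_r^r\le C_r^2\norm{\Delta_2^{1/2}f}_r^r$ on
$\dom\cE_2$.
\end{theorem}

For the next result, $M$ is a complete connected Riemannian manifold without
boundary, and $dm=e^{-W}d\mathrm{vol}$ with $W$ smooth. A function on $T^*M$ is
\emph{parallel} if parallel transport preserves it. The Riemannian norm is
always parallel, and so is every fixed norm on $\mathbb R^n$.

\begin{theorem}[Nonnegative curvature]\label{thm:curvature}
Suppose that $\Ric+\nabla^2W\ge0$. Let $N$ be a parallel norm, let
$1<p<\infty$, and let $\cE$ be given by \eqref{eq:Np}. If
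$\max\{1,2/p\}<r<\infty$, then
\[
 C^{-1}\norm{\Delta^{1/2}f}_r\le\norm{N(df)^{p/2}}_r\le C\norm{\Delta^{1/2}f}_r
 \qquad(f\in\dom\cE),
\]
where $C$ depends only on $p$ and $r$. For $r\ge2$ one can take $C=C_p\,r$.
\end{theorem}

The theorem covers every normed space with Lebesgue or Gaussian measure. Its
range of exponents is optimal; see Section~\ref{sec:limit}. We do not treat
Finsler metrics that are not parallel, or discrete curvature conditions.

We record two consequences. The first does not mention square roots; compare
the Lipschitz approximation theorems of \cite{ABT} for Hilbertian norms. The
second is a nonlinear form of the reverse inequality of Auscher--Coulhon
\cite{AC}.

\begin{corollary}\label{cor:approx}
Let $M,m,N$ be as in Theorem~\ref{thm:curvature}, and let $1<a<b<2a$. For
$f\in C_c^\infty(M)$ and $t>0$ there is a function $h$ with
\[
 m\{h\ne f\}\le t,\qquad
 \norm{N(dh)}_b\le C_{a,b}\,t^{1/b-1/a}\norm{N(df)}_a.
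\]
\end{corollary}

\begin{corollary}\label{cor:groups}
On a Cayley graph of an infinite group of polynomial growth, take $\mu_e=1$ and
$\Phi_e(s)=|s|^p$, where $1<p<\infty$. If $\max\{1,2/p\}<r\le2$, then
$\norm{\Delta^{1/2}f}_r$ and $\norm{Df}_r$ are equivalent on finitely supported
functions.
\end{corollary}

\section{A nonlinear obstacle decomposition}

Throughout this section $\cE$ is an energy. The first lemma contains the $L^2$
theory of \cite{Barbu,Brezis72} in the form that we need.

\begin{lemma}[Square root]\label{lem:root}
The functional $\cQ$ is an energy, and its defining infimum has a unique
minimizer whenever it is finite. For $g\in\partial\cQ(f)$ we have
$\cE(f)\le\norm g_2^2$. If $f\in\dom\cE$, then $\Lambda f$ exists and is the
unique element of $\partial\cQ(f)$ with $\norm{\Lambda f}_2^2=\cE(f)$. Its
Poisson extension satisfies
\begin{equation}\label{eq:average}
 \frac1t\int_0^t\cE(U(s))\,ds\le\cE(f)\quad(t>0),\qquad
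 U'(t)=-\Lambda U(t)\quad\text{for a.e. }t.
\end{equation}
\end{lemma}

\begin{proof}
As a function of $(f,U')\in L^2(m)\times L^2(0,\infty;L^2(m))$, the action is
convex and lower semicontinuous, and it is strictly convex and coercive in
$U'$. Weak compactness gives the unique minimizer and the lower semicontinuity
of the convex functional $\cQ$. Given two paths $U_1,U_2$, form
$U_1-\phi(U_1-U_2)$ and $U_2+\phi(U_1-U_2)$. As in the graph example, this does
not increase the sum of the squares of their time increments. Together with
\eqref{eq:markov} for $\cE$, this proves \eqref{eq:markov} for $\cQ$.

If $\cE\le a^2$ on the segment $[f,h]$, traversing it at speed $a>0$ costs at
most $a\norm{f-h}_2$. Hence
\begin{equation}\label{eq:segment}
 \cQ(f)\le a\norm{f-h}_2+\cQ(h).
\end{equation}
In particular, $\cQ(f)\le\cE(f)^{1/2}\norm f_2$. For $f,h\in\dom\cE$, apply
\eqref{eq:segment} to $f$ and $f+s(h-f)$, use the convexity of $\cQ$ and $\cE$,
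and let $s\downarrow0$. We obtain
\[
 \cQ(h)\ge\cQ(f)-\cE(f)^{1/2}\norm{h-f}_2.
\]
This extends to every $h$ with $\cQ(h)<\infty$. Indeed, the minimizing path from
$h$ contains points of $\dom\cE$ that tend to $h$ and at which $\cQ\le\cQ(h)$.
The Hahn--Banach theorem now gives $g\in\partial\cQ(f)$ with
$\norm g_2^2\le\cE(f)$.

Conversely, let $g\in\partial\cQ(f)$, let $U$ be the minimizer, and put
$v_t=(f-U(t))/t$. Jensen's inequality gives
\[
 2\langle g,v_t\rangle\ge\frac2t\bigl(\cQ(f)-\cQ(U(t))\bigr)
 \ge\norm{v_t}_2^2+\frac1t\int_0^t\cE(U(s))\,ds.
\]
Therefore
\[
 \norm{g-v_t}_2^2+\frac1t\int_0^t\cE(U(s))\,ds\le\norm g_2^2.
\]
Lower semicontinuity as $t\downarrow0$ shows that $\cE(f)\le\norm g_2^2$, and
that $v_t\to g$ if equality holds. The first part of \eqref{eq:average} also
follows. The second holds because $U(t+\cdot)$ is the minimizer for $U(t)$.
\end{proof}

Suppose that $g\in\partial\cQ(f)$ and $k\in\partial\cQ(h)$. Adding the two
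subgradient inequalities and using \eqref{eq:markov} for $\cQ$, we obtain
\begin{equation}\label{eq:monotone}
 \int(g-k)\,\phi(f-h)\,dm\ge0
\end{equation}
for every nondecreasing Lipschitz $\phi$ with $\phi(0)=0$. This is the
complete accretivity of \cite{BC}. Write
$T_\lambda(s)=\max\{-\lambda,\min\{s,\lambda\}\}$.

\begin{lemma}[Kato inequality]\label{lem:kato}
Let $f,h\in\dom\cE$, and suppose that $\Omega=\{f\ne h\}$ has finite measure.
Then
\[
 \int_{X\setminus\Omega}|\Lambda f-\Lambda h|\,dm
 \le\int_\Omega|\Lambda f-\Lambda h|\,dm.
\]
\end{lemma}

\begin{proof}
Let $f_\varepsilon=(I+\varepsilon\partial\cQ)^{-1}f$, and define
$h_\varepsilon$ in the same way. Inequality \eqref{eq:monotone} for
$f_\varepsilon,h_\varepsilon$, with $\phi(s)=T_1(s/\delta)$ and
$\delta\downarrow0$, gives
$\norm{f_\varepsilon-h_\varepsilon}_1\le\norm{f-h}_1$. Write
$f_\varepsilon-h_\varepsilon=f-h-\varepsilon b_\varepsilon$. Then
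\[
 \varepsilon\int_{X\setminus\Omega}|b_\varepsilon|
 \le\int_\Omega\bigl(|f-h|-|f-h-\varepsilon b_\varepsilon|\bigr)
 \le\varepsilon\int_\Omega|b_\varepsilon|.
\]
Yosida approximations converge in $L^2$ to the subgradient of least norm
\cite[Proposition 2.6]{Brezis73}. Hence $b_\varepsilon\to\Lambda f-\Lambda h$ in
$L^2$, and Fatou's lemma finishes the proof.
\end{proof}

For $g\in L^2$, let $g^*$ be the nonincreasing rearrangement of $|g|$ on
$(0,\infty)$, and put $g^{**}(t)=t^{-1}\int_0^tg^*$.

\begin{proposition}[Decomposition]\label{prop:obstacle}
Let $f\in\dom\cE$ and $g=\Lambda f$. For every $t>0$,
\begin{equation}\label{eq:obstacle}
 L(t,f)\le t\,g^{**}(t)^2+\int_t^\infty(g^*)^2=\int_t^\infty(g^{**}-g^*)^2.
\end{equation}
The last integral equals $\cE(f)$ at $t=0$.
\end{proposition}

\begin{proof}
The middle expression has derivative $-(g^{**}-g^*)^2$. Since $g^{**}$ is
monotone and belongs to $L^2$, the function $t\,g^{**}(t)^2$ tends to zero at
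$0$ and at $\infty$. This proves the two identities.

Fix $\lambda>g^{**}(t)$ and $\varepsilon,\kappa>0$. Put
\[
 \beta(s)=T_\lambda(s/\varepsilon)+\kappa s,\qquad
 J_\varepsilon(h)=\cQ(h)+\int_X\int_0^{f-h}\beta(s)\,ds\,dm.
\]
The functional $J_\varepsilon$ is $\kappa$-strongly convex and has a minimizer
$h_\varepsilon$. With $w=f-h_\varepsilon$, we have
\[
 k:=\beta(w)\in\partial\cQ(h_\varepsilon),\qquad
 \kappa\norm w_2^2\le2\cQ(f).
\]
Let $\Psi$ be even and convex, with $\Psi(0)=0$ and $\Psi'$ Lipschitz.
Inequality \eqref{eq:monotone} with $\phi=\Psi'\circ\beta$ gives
\[
 \int\bigl(\Psi(g)-\Psi(k)\bigr)\ge\int\Psi'(k)(g-k)\ge0.
\]
Put $b=T_\lambda(w/\varepsilon)$, so that $|b|\le\min\{|k|,\lambda\}$.
Approximating $(|\cdot|-s)_+$ from below by such functions $\Psi$, we obtain
\begin{equation}\label{eq:majorization}
 \int(|b|-s)_+\,dm\le\int(|g|-s)_+\,dm\qquad(s\ge0).
\end{equation}

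Let $a=g^*(t)<\lambda$. For $0\le s\le a$, the right side of
\eqref{eq:majorization} is at most $t(\lambda-s)+\int_t^\infty(g^*-s)_+$. At
$s=a$ this is $t(\lambda-a)$. Two consequences follow. First, since
$|b|=\lambda$ on $\{|w|\ge\varepsilon\lambda\}$,
\begin{equation}\label{eq:support}
 m\{|w|\ge\varepsilon\lambda\}\le t.
\end{equation}
Second, for $a\le s\le\lambda$,
\[
 \int(|b|-s)_+\le\frac{\lambda-s}{\lambda-a}\int(|b|-a)_+\le t(\lambda-s).
\]
Integrating these bounds over $0<s<\lambda$ gives
$\norm b_2^2\le t\lambda^2+\int_t^\infty(g^*)^2$. By Lemma~\ref{lem:root},
\begin{equation}\label{eq:energybound}
 \cE(h_\varepsilon)^{1/2}\le\norm k_2
 \le\Bigl(t\lambda^2+\int_t^\infty(g^*)^2\Bigr)^{1/2}+\sqrt{2\kappa\cQ(f)}.
\end{equation}

As $\varepsilon$ decreases, $J_\varepsilon$ increases, and its minimum stays
below $\cQ(f)$. For $\varepsilon'<\varepsilon$, strong convexity gives
\[
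 \tfrac\kappa2\norm{h_\varepsilon-h_{\varepsilon'}}_2^2
 \le\min J_{\varepsilon'}-\min J_\varepsilon.
\]
Hence $h_\varepsilon$ converges in $L^2$ to some $h$. By \eqref{eq:support} and
Fatou's lemma, $m\{h\ne f\}\le t$. By lower semicontinuity, $h$ satisfies the
bound in \eqref{eq:energybound}. Finally, let $\kappa\downarrow0$ and
$\lambda\downarrow g^{**}(t)$ in the resulting bound for $L(t,f)$.
\end{proof}

\section{Proofs of the geometry-free estimates}

Let $g=\Lambda f$, which we may assume to be nonzero. Put $z=g^{**}$ and
$O=g^{**}-g^*$, so that $0\le O\le z$ and $O(t)=-tz'(t)$.

\subsection{The endpoint and strong estimates}
\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
Since $g^*\le z(t)$ on $(t,\infty)$, inequality \eqref{eq:obstacle} gives
$L(t,f)\le z(t)\norm g_1\le\norm g_1^2/t$. By \eqref{eq:local} and Chebyshev's
inequality,
\[
 \mu\{|Df|>\lambda\}\le Ht+\frac{L(t,f)}{\lambda^2}
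 \le Ht+\frac{\norm g_1^2}{t\lambda^2}.
\]
The choice $t=\norm g_1/(\lambda\sqrt H)$ proves \eqref{eq:weak}.

Now put $G(t)=\sqrt H\,|Df|^*(Ht)$, so that
$\norm G_r=H^{1/2-1/r}\norm{Df}_r$. If $m\{h\ne f\}\le t$, then $|Df|=|Dh|$
outside a set of measure at most $Ht$. Hence
\[
 \int_t^\infty G^2\le L(t,f)\le\int_t^\infty O^2,\qquad
 \int_0^\infty G^2=\int_0^\infty O^2.
\]
By the layer-cake formula, $\int\omega G^2\le\int\omega O^2$ for every
nondecreasing weight $\omega\ge0$. The opposite inequality holds for
nonincreasing weights.

Let $1<r<2$ and $g\in L^r$. Hardy's inequality gives
$\norm z_r\le\frac r{r-1}\norm g_r$. Taking $\omega=z^{r-2}$ and integrating by
parts, we find
\[
 \int z^{r-2}G^2\le\int z^{r-2}O^2\le\int z^{r-1}O=\frac1r\int z^r.
\]
H\"older's inequality yields $\norm G_r\le r^{-1/2}\norm z_r$, which proves
\eqref{eq:strong}.

Let $r>2$ and $K>0$. Put $z_K=\min\{z,K\}$, $\omega=z_K^{r-2}$, and
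$\psi(x)=\int_0^xs\min\{s,K\}^{r-2}ds$. All the following integrals are finite
because $z\in L^2$. Integration by parts gives
\[
 \int\omega zO=\int\psi(z)\ge\frac1r\int\omega z^2.
\]
By the Cauchy--Schwarz and H\"older inequalities,
\[
 \norm{z_K}_r^r\le\int\omega z^2\le r^2\int\omega O^2
 \le r^2\int\omega G^2\le r^2\norm{z_K}_r^{r-2}\norm G_r^2.
\]
Letting $K\to\infty$ and using $g^*\le z$ proves \eqref{eq:reverse}. The case
$r=2$ is Lemma~\ref{lem:root}.
\end{proof}

\subsection{The Lusin formula}
For a nonincreasing function $u\ge0$ we have
$t^{-1}\int_t^\infty u^2\le\sum_{j\ge0}2^ju(2^jt)^2$. Hence, for $0<r<2$,
\begin{equation}\label{eq:dyadic}
 \int_0^\infty\Bigl(\frac1t\int_t^\infty u^2\Bigr)^{r/2}dt
 \le\sum_{j\ge0}2^{j(r/2-1)}\int_0^\infty u^r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lusin}]
The upper bound follows from \eqref{eq:obstacle}, from \eqref{eq:dyadic} with
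$u=z$, and from Hardy's inequality.

For the lower bound, let $h\in\dom\cE$ satisfy $m\{h\ne f\}\le t$, and write
$g=\Lambda h+b$. Lemma~\ref{lem:kato} gives
\[
 \norm b_1\le2\int_{\{h\ne f\}}|b|\le2tz(t)+2\sqrt{t\,\cE(h)}.
\]
For $K\ge1$ we also have $Kt\,z(Kt)\le\norm b_1+\sqrt{Kt\,\cE(h)}$. Taking the
infimum over $h$, we obtain
\[
 z(Kt)\le\frac2Kz(t)+3\Bigl(\frac{L(t,f)}t\Bigr)^{1/2}.
\]
Choose $K=4^{r/(r-1)}$ and take norms in $L^r(0,S)$, where $S<\infty$. The left
side has norm at least $4K^{-1}\norm z_{L^r(0,S)}$, and
$\norm z_{L^r(0,S)}$ is finite because $z\in L^2$. Absorb the first term on the
right and let $S\to\infty$.

The last assertion follows because $L(t,f)$ is monotone in $\cE$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
By Theorem~\ref{thm:endpoint}, only the reverse inequality for $r<2$ remains.
Let $\mathcal M$ be the Hardy--Littlewood maximal function of
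$x\mapsto\max_{y\sim x}|f(x)-f(y)|$. The graph is doubling and satisfies the
$L^1$ Poincar\'e inequality. Therefore \cite[Theorem 3.2]{HK}
\[
 |f(x)-f(y)|\le C\operatorname{dist}(x,y)\bigl(\mathcal M(x)+\mathcal M(y)\bigr).
\]
Put $\lambda=\mathcal M^*(t)$, and extend $f$ from $\{\mathcal M\le\lambda\}$ to
a $2C\lambda$-Lipschitz function $h$. Then $m\{h\ne f\}\le t$, and $h$ is finitely
supported. Estimating separately the edges that meet $\{\mathcal M>\lambda\}$
gives
\[
 L(t,f)\le C't\lambda^p+C'\int_t^\infty(\mathcal M^*)^p
 \le C''\int_{t/2}^\infty(\mathcal M^*)^p.
\]
Apply Theorem~\ref{thm:lusin}, inequality \eqref{eq:dyadic} with
$u=(\mathcal M^*)^{p/2}$, and the maximal theorem at the exponent $pr/2>1$.
\end{proof}

\section{Proof of the dimension-free estimates}

Theorem~\ref{thm:endpoint} already gives one inequality on each side of $r=2$.
We prove the other for smooth integrands and then pass to a limit.

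\subsection{Stability of the square root}
\begin{lemma}[Stability]\label{lem:stability}
Let $\cE_j,\cE$ be energies such that
\begin{enumerate}
\item[(a)] $\cE(h)\le\liminf\cE_j(h_j)$ whenever $h_j\to h$ weakly in $L^2$;
\item[(b)] each $h\in\dom\cE$ is a strong limit of functions $h_j$ with
$\cE_j(h_j)\to\cE(h)$.
\end{enumerate}
If $f_j\to f$ in $L^2$ and $\cE_j(f_j)\to\cE(f)<\infty$, then
$\Lambda_jf_j\to\Lambda f$ in $L^2$.
\end{lemma}

\begin{proof}
Weak compactness of the velocities of the minimizers, (a), and Fatou's lemma
give $\cQ(f)\le\liminf\cQ_j(f_j)$.

Let $\cQ(h)<\infty$ and $\varepsilon>0$, and let $U$ be the minimizer for $h$. We
have $\norm{U(T)}_2=O(\sqrt T)$ and $\liminf_{T\to\infty}T\cE(U(T))=0$. We can
therefore join a suitable $U(T)$ to $0$ by a segment and remain at $0$
afterwards. This gives a path $\widetilde U$ of action at most
$\cQ(h)+\varepsilon$. Let $u_k$ be its average over $[k\delta,(k+1)\delta]$.
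Only finitely many $u_k$ are nonzero, and Jensen's inequality gives
\[
 \frac12\sum_{k\ge0}\Bigl(\frac{\norm{u_{k+1}-u_k}_2^2}\delta
 +\delta\,\cE(u_k)\Bigr)\le\cQ(h)+\varepsilon.
\]
Replace the nonzero $u_k$ by their approximations from (b), and interpolate
linearly. We obtain $h_j\to u_0$ with
$\limsup\cQ_j(h_j)\le\cQ(h)+\varepsilon$.

Let $g$ be a weak limit point of the bounded sequence $\Lambda_jf_j$. The
subgradient inequality for $\cQ_j$ yields
$\cQ(h)+\varepsilon\ge\cQ(f)+\langle g,u_0-f\rangle$. Letting $\delta$ and then
$\varepsilon$ tend to zero shows that $g\in\partial\cQ(f)$. Also
$\norm g_2^2\le\lim\cE_j(f_j)=\cE(f)$. By Lemma~\ref{lem:root}, $g=\Lambda f$.
The norms converge, so the convergence is strong.
\end{proof}

\subsection{Smooth integrands}
Put $s=\min\{p,2\}$ and $\sigma=s/(s-1)\ge2$. For $2/s<r<\infty$ with $r\ne2$,
put $\alpha=|r/2-1|$. If $r<2$, then $\alpha\sigma<1$. For $\delta>0$ define
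\[
 \omega(x)=\begin{cases}(x/(1+\delta x))^\alpha,&r>2,\\
 (x+\delta)^{-\alpha},&r<2,\end{cases}
 \qquad\varphi(x)=\int_0^x\omega.
\]
The weight $\omega$ is bounded and monotone, and $x|\omega'(x)|\le\alpha\omega(x)$.
As $\delta\downarrow0$, $\varphi(x)$ increases to $\frac2rx^{r/2}$.

\begin{proposition}\label{prop:smooth}
Let $F>0$ be a smooth even parallel function on $T^*M$. Suppose that, on each
fiber, $F^{1/s}$ is convex and $c_1I\le F''\le c_2I$ for some $c_1,c_2>0$. Put
$F_0=F(0)$, and let $\cE(f)=\int(F(df)-F_0)\,dm$ on $W^{1,2}(M,m)$. For
$f\in\dom\cE$ and $K\ge0$, set
\[
 I_K(f)=\int\Bigl(\varphi\bigl(F(df)+K(\Lambda f)^2\bigr)-\varphi(F_0)\Bigr)dm.
\]
Then
\begin{align}
 I_0(f)&\le\tfrac14I_K(f),\quad K=4(2+\alpha\sigma),&&\text{if }r>2,
 \label{eq:large}\\
 I_1(f)&\le\frac4{1-\alpha\sigma}\,I_0(f)&&\text{if }r<2.\label{eq:small}
\end{align}
\end{proposition}

\begin{proof}
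Let $U$ be the Poisson extension of $f$. We write $d$ for the differential in
the space variable and $\dv$ for the divergence with respect to $m$. Set
\[
 v=U_t,\qquad P=F(dU),\qquad Z=\tfrac12F'(dU),\qquad a=\tfrac12F''(dU).
\]
The Euler equation is $v_t+\dv Z=0$. In a frame obtained by radial parallel
transport, $F$ has constant coefficients. The equation is thus locally
uniformly elliptic with smooth structure. By the De Giorgi--Nash and Schauder
theorems \cite{Giusti}, $U$ is smooth on $(0,\infty)\times M$.

\emph{Step 1: pointwise identities.} Define
\[
 \cL u=u_{tt}+\dv(a\,du),\qquad\gamma(u)=u_t^2+a(du,du).
\]
Differentiating the equation in $t$ gives $\cL v=0$. Let $B=\nabla dU$. Since
$F$ is parallel, $\nabla Z=aB$ and $dP=2BZ$, and hence $a\,dP=2\nabla_ZZ$. Also,
\begin{equation}\label{eq:time}
 P_t=2\,dv(Z),\qquad P_{tt}=2a(dv,dv)+2\,dv_t(Z).
\end{equation}
Bochner's formula for a vector field reads
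\[
 \dv(\nabla_ZZ)-Z(\dv Z)=\tr\bigl((\nabla Z)^2\bigr)+(\Ric+\nabla^2W)(Z,Z).
\]
Since $\tr((aB)^2)=|a^{1/2}Ba^{1/2}|_{\rm HS}^2$, it follows that
\begin{equation}\label{eq:bochner}
 \cL P\ge2a(dv,dv)+2|a^{1/2}Ba^{1/2}|_{\rm HS}^2\ge0.
\end{equation}
Convexity of $F^{1/s}$ means that $F'\otimes F'\le\sigma FF''$. Equivalently,
$|a^{-1/2}Z|^2\le\sigma P/2$. Combining \eqref{eq:time}, $dP=2BZ$ and
\eqref{eq:bochner}, we obtain
\begin{equation}\label{eq:gradient}
 \gamma(P)\le2|a^{-1/2}Z|^2\,\cL P\le\sigma P\,\cL P.
\end{equation}
Finally, \eqref{eq:time} and $\dv Z=-v_t$ give the weighted identity
\begin{equation}\label{eq:identity}
 \partial_t^2\varphi(P)=2\omega(P)\gamma(v)+\omega'(P)R
 +2\dv\bigl(\omega(P)v_tZ\bigr),
\end{equation}
where $R=2\bigl(P_t\,dv(Z)-v_t\,dP(Z)\bigr)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:remainder}
 |R|\le\bigl(2\sigma P\,\gamma(P)\gamma(v)\bigr)^{1/2}.
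\end{equation}

\emph{Step 2: integration.} The functions $v$ and $|dU|$ are square integrable
on $(0,\infty)\times M$, the matrix $a$ is bounded, and $|Z|\le C|dU|$. Test
$\cL v=0$ against $\eta^2v$, and test $\cL P$ against $\eta^2$, where $\eta$ is a
Lipschitz cutoff. The first inequality in \eqref{eq:gradient} then gives
\[
 \iint\eta^2\bigl(\gamma(v)+\cL P\bigr)
 \le C\iint\gamma(\eta)\bigl(v^2+|dU|^2\bigr).
\]
Here $C$ may depend on $c_1,c_2$; the estimate is used only for integrability.
By completeness, $\gamma(v)$ and $\cL P$ are integrable on each strip
$[t_1,t_2]\times M$ with $0<t_1<t_2<\infty$.

Let $P_K=P+Kv^2$. We have
\[
 \cL\varphi(P_K)=\omega(P_K)\bigl(\cL P+2K\gamma(v)\bigr)+\omega'(P_K)\gamma(P_K).
\]
By \eqref{eq:gradient} and \eqref{eq:remainder}, this expression and
$\omega'(P)R$ are integrable on strips. So are the vector fields
$a\,d\varphi(P_K)$ and $\omega(P)v_tZ$. Testing against cutoffs that exhaust $M$
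therefore removes the divergence terms.

Put $\Theta_K(t)=\int(\varphi(P_K)-\varphi(F_0))\,dm$. This function is
integrable on $(0,\infty)$, since $\varphi$ is Lipschitz and
$0\le P-F_0\le C|dU|^2$. In the sense of distributions on $(0,\infty)$,
\begin{equation}\label{eq:second}
 \Theta_K''=\int\cL\varphi(P_K)\,dm,\qquad
 \Theta_0''=\int\bigl(2\omega(P)\gamma(v)+\omega'(P)R\bigr)dm.
\end{equation}
In the next two steps, $\omega$ and $\omega'$ are evaluated at $P$.

\emph{Step 3: $r>2$.} Here $\omega'\ge0$. By \eqref{eq:remainder} and
$\cL P\ge0$,
\[
 \omega'|R|\le\tfrac12\omega'\gamma(P)+\sigma P\omega'\gamma(v)
 \le\tfrac12\cL\varphi(P)+\alpha\sigma\,\omega\gamma(v).
\]
Thus \eqref{eq:second} gives
$\Theta_0''\le2(2+\alpha\sigma)\int\omega\gamma(v)$. On the other hand,
$\cL\varphi(P_K)\ge2K\omega\gamma(v)$. For the stated value of $K$, we conclude
that $\Theta_0''\le\frac14\Theta_K''$.

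\emph{Step 4: $r<2$.} Here $\omega'\le0$, and \eqref{eq:gradient} gives
\[
 (1-\alpha\sigma)\,\omega\cL P\le\cL\varphi(P)\le\omega\cL P.
\]
Moreover,
\[
 |\omega'R|\le\alpha\sigma\,\omega\bigl(2\cL P\,\gamma(v)\bigr)^{1/2}
 \le\omega\bigl(\tfrac12\cL P+\gamma(v)\bigr).
\]
Hence \eqref{eq:second} yields $\int\omega\gamma(v)\le\frac32\int\omega\cL P$.
Since $\omega$ is decreasing,
\[
 \Theta_1''\le\int\omega\bigl(\cL P+2\gamma(v)\bigr)
 \le4\int\omega\cL P\le\frac4{1-\alpha\sigma}\,\Theta_0''.
\]

\emph{Step 5: boundary values.} An integrable convex function on $(0,\infty)$ is
nonnegative. Steps 3 and 4 therefore give the corresponding inequalities for
the functions $\Theta_K$ themselves, almost everywhere. By
\eqref{eq:average}, $\Theta_K(t)=I_K(U(t))$ for almost every $t$. So
\eqref{eq:large} or \eqref{eq:small} holds with $U(t)$ in place of $f$.

Again by \eqref{eq:average}, we can choose such times $t_j\downarrow0$ with
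$\cE(U(t_j))\le\cE(f)$. Lower semicontinuity and the uniform convexity of $F$
give $dU(t_j)\to df$ in $L^2$. Lemma~\ref{lem:stability}, with $\cE_j=\cE$,
gives $\Lambda U(t_j)\to\Lambda f$ in $L^2$. Hence $I_K(U(t_j))\to I_K(f)$.
\end{proof}

\subsection{Passage to an arbitrary norm}\label{sec:limit}
\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
On each fiber, let $F_j$ be the convolution of
\[
 \xi\longmapsto\inf_\zeta\bigl(N(\zeta)^p+j|\xi-\zeta|^2\bigr)+j^{-1}|\xi|^2
\]
with a radial mollifier of radius $1/j$. Then $F_j$ is smooth, positive, even
and parallel, and $2j^{-1}I\le F_j''\le2(j+j^{-1})I$. The $s$th root of each of
the three terms is convex in $(\xi,\zeta)$. By Minkowski's inequality this
property passes to their sum, then to the infimum, and then to the convolution.
Proposition~\ref{prop:smooth} therefore applies to $F_j$.

The functions $\widetilde F_j=F_j-F_j(0)$ converge to $N^p$ locally uniformly on
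each fiber, and $F_j(0)\to0$. Since $N^p$ is superlinear, the Legendre transforms
$\widetilde F_j^{\,\#}$ also converge locally uniformly. For a smooth compactly
supported vector field $Z$,
\[
 \cE_j(h_j)\ge-\int h_j\dv Z\,dm-\int\widetilde F_j^{\,\#}(Z)\,dm.
\]
Passing to the limit and taking the supremum over $Z$ proves condition (a) of
Lemma~\ref{lem:stability}.

The space $C_c^\infty(M)$ is dense in $\dom\cE$ for the norm
$\norm f_2+\norm{df}_p$. To see this, truncate the small and large values of
$f$, use cutoffs provided by completeness, and mollify. A diagonal choice thus
gives, for each $f\in\dom\cE$, functions $f_j\in C_c^\infty$ such that
\[
 f_j\to f\ \text{in }L^2,\qquad
 \widetilde F_j(df_j)\to|Df|^2\ \text{in }L^1.
\]
This proves (b), and Lemma~\ref{lem:stability} gives
$\Lambda_jf_j\to g=\Lambda f$ in $L^2$. Since $\varphi$ is Lipschitz, we may pass
to the limit in \eqref{eq:large} and \eqref{eq:small}.

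For $r<2$, we then let $\delta\downarrow0$ and obtain
\[
 \norm g_r^r\le\frac4{1-\alpha\sigma}\norm{Df}_r^r.
\]
For $r>2$, we have $\varphi(cx)\le c^{r/2}\varphi(x)$ for $c\ge1$, and
$x+y\le\max\{(1+1/r)x,(r+1)y\}$. Hence
$\varphi(x+y)\le2\varphi(x)+\varphi((r+1)y)$, and
\[
 \int\varphi(|Df|^2)\le\frac14\int\varphi\bigl(|Df|^2+Kg^2\bigr)
 \le\frac12\int\varphi(|Df|^2)+\frac14\int\varphi\bigl((r+1)Kg^2\bigr).
\]
The left side is finite, so the first term on the right can be absorbed. Let
$\delta\downarrow0$. Since $(r+1)K\le3\sigma r^2$, we obtain
$\norm{Df}_r\le r\sqrt{3\sigma}\,\norm g_r$. Theorem~\ref{thm:endpoint} supplies
the remaining inequalities.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Take $p=b$ and $r=2a/b$, so that $\max\{1,2/p\}<r<2$. Since
$g^*(t)\le g^{**}(t)\le t^{-1/r}\norm g_r$ for $g=\Lambda f$,
Proposition~\ref{prop:obstacle} and Theorem~\ref{thm:curvature} give
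\[
 L(t,f)\le Ct^{1-2/r}\norm{\Lambda f}_r^2\le C't^{1-b/a}\norm{N(df)}_a^b.
\]
Choose $h$ whose energy is at most twice the right side.
\end{proof}

Finally, the restriction $r>2/p$ in Theorem~\ref{thm:curvature} is necessary
when $p<2$. On $\mathbb R$, let $f_\varepsilon$ equal $1$ on $[0,1]$, vanish
outside $[-\varepsilon,1+\varepsilon]$, and be linear in between. Then
$\norm{Df_\varepsilon}_r^r=2\varepsilon^{1-pr/2}$. Suppose that
$\varepsilon\le t\le1/4$ and that $h$ differs from $f_\varepsilon$ on a set of
measure at most $t$. Then $h$ takes both values $0$ and $1$ on $[-3t,2t]$, so
$L(t,f_\varepsilon)\ge(5t)^{1-p}$. By Theorem~\ref{thm:lusin},
\[
 \norm{\Delta^{1/2}f_\varepsilon}_r^r\ge c\int_\varepsilon^{1/4}t^{-pr/2}\,dt.
\]
As $\varepsilon\downarrow0$, the reverse inequality fails for every
$1<r\le2/p$.

\end{document}
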